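\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\Bern}{\mathrm{Bern}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\pr}[1]{\textnormal{\textsc{#1}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newsavebox{\algsave}
\newenvironment{algbox}
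{\par\medskip\noindent\begin{lrbox}{\algsave}\begin{minipage}{0.97\textwidth}}
{\end{minipage}\end{lrbox}\fbox{\usebox{\algsave}}\par\medskip}

\begin{document}

\title{An Elementary Reduction to Sparse PCA:\\ Strong Hardness from One Matrix Product}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Brennan and Bresler proved that weak forms of the planted clique conjecture already imply tight computational lower bounds for sparse PCA in the spiked covariance model. Their reduction turns an $N$-vertex graph into an empirical covariance matrix and then into $n\gg N^3$ samples, and its analysis rests on the convergence of Wishart matrices to the Gaussian orthogonal ensemble. We give a short proof of their theorem that never forms a covariance matrix. Our results are the following.
\begin{itemize}
\item A spiked Gaussian matrix can be turned into samples from the spiked covariance model by multiplying it by a fresh Gaussian matrix, adding that matrix back, and adding correlated noise. The map is exact outside an event of exponentially small probability, and its analysis is a covariance calculation.
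\item The resulting reduction from planted dense subgraph needs only $n\ge N$. Hardness for subgraphs of size $o(N^\alpha)$ therefore gives tight lower bounds at sparsities $k=o(\min\{n,d\}^\alpha)$ in dimension $d$. This replaces the condition $k=o(n^{\alpha/3})$ by $k=o(n^\alpha)$, as Brennan and Bresler asked.
\end{itemize}
The only result from random matrix theory that we use is the standard tail bound for the norm of a Gaussian matrix.
\end{abstract}

\section{Introduction}

In the spiked covariance model of sparse principal component analysis \cite{JL09}, one observes $X=(X_1,\dots,X_n)$ and must decide between
$$H_0: X\sim\mN(0,I_d)^{\otimes n}\qquad\text{and}\qquad H_1: X\sim\mN(0,I_d+\theta vv^\top)^{\otimes n},$$
where $v\in\bR^d$ is an unknown unit vector with $k$ nonzero entries. Suppose that $k^2\ll\min\{n,d\}$ and ignore logarithmic factors. Exhaustive search succeeds once $\theta$ exceeds $\sqrt{k/n}$, while the known polynomial-time tests need $\theta$ to exceed $\sqrt{k^2/n}$ \cite{BR13a,BR13b}. We call a computational lower bound \emph{tight} if it reaches this second threshold up to logarithmic factors.

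The usual explanation for the gap is the planted clique (\pr{pc}) conjecture, which asserts that a clique of size $o(N^{1/2})$ planted in $\mG(N,1/2)$ cannot be detected in polynomial time. The main theorem of Brennan and Bresler \cite{BB19} shows that much less is enough. If cliques of size $o(N^\alpha)$ are hard to detect for some $\alpha>0$, then sparse PCA is hard all the way to $\sqrt{k^2/n}$, provided $k$ is at most a small power of $n$ and $d$. Their proof combines many reduction primitives with a high-dimensional central limit theorem. This leads to the question studied here.

\begin{question}
Can tight hardness of sparse PCA be derived from weak planted clique assumptions by a direct calculation, without approximating the law of an empirical covariance matrix?
\end{question}

We show that it can, and that the direct calculation proves more.

\subsection{Prior Reductions and the Cost of Passing Through Wishart Matrices}

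The following reductions are the closest to ours.
\begin{itemize}
\item \textbf{Berthet--Rigollet (2013) and Wang--Berthet--Samworth (2016).} The reductions in \cite{BR13a,WBS16} give tight bounds under the full \pr{pc} conjecture. They apply to algorithms that must work for a whole class of sub-Gaussian distributions.
\item \textbf{Gao--Ma--Zhou (2017) and Brennan--Bresler--Huleihel (2018).} The reductions in \cite{GMZ17,BBH18} produce Gaussian samples. For $k\ll\sqrt n$ they reach $\theta\approx k^2/n$, the square of the desired value. In \cite{BBH18}, the samples are obtained by multiplying a Gaussianized adjacency matrix by a random orthogonal matrix.
\item \textbf{Brennan--Bresler (2019).} The reduction in \cite{BB19} reaches $\theta\approx\sqrt{k^2/n}$ by letting the graph play the role of the empirical covariance matrix. It makes three clones of the input, uses them to build the mean and two cross terms of a Gaussian approximation to a spiked Wishart matrix, and recovers samples with a Haar orthogonal matrix. The approximation comes from the Wishart--\pr{goe} comparison theorem \cite{BDER16,JL15}, which requires $n\gg N^3$.
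\item \textbf{Bresler--Harbuzova (2025).} The paper \cite{BH25} gives reductions in the opposite direction, from the spiked covariance model to the spiked Wigner model. Its account of known lower bounds leaves open the sparsities $k\gg n^{1/6}$ when $n=d^\gamma$ and $1<\gamma<3$.
\end{itemize}
The comparison theorem is the deepest ingredient of \cite{BB19} and is also the source of its restriction on $k$. Our reduction uses neither this theorem nor a substitute for it.

\subsection{Summary of Results and Structure of the Paper}

As in \cite{BB19}, we reduce from planted dense subgraph, which includes \pr{pc} as a special case.

\begin{theorem}[Informal Main Theorem]
Let $\alpha\in(0,1/2]$ and $0<q<p\le1$ be constants. Suppose that planted dense subgraphs of size $o(N^\alpha)$, with edge densities $p$ and $q$, cannot be detected in randomized polynomial time. Then neither can the spike in the spiked covariance model, whenever $n$ and $d$ are polynomially related,
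$$k=o\left(\min\{n,d\}^\alpha\right)\qquad\text{and}\qquad\theta\le c\sqrt{\frac{k^2}{n\log n}},$$
where $c=c(p,q)>0$.
\end{theorem}

The formal statements are Theorem \ref{thm:main} and Corollary \ref{cor:main}. They contain Theorem 5.1 and Corollary 5.1 of \cite{BB19}, with the same logarithmic factor and the same formulation of sparse PCA. They also settle two questions from Section 9.1 of that paper: the exponent $\alpha/3$ improves to $\alpha$, and the case $\alpha=1/2$ gives tight bounds for the simple vs.\ simple formulation at every $k=o(\sqrt n)$ when $d\ge n$.

Sections \ref{sec:problems} and \ref{sec:background} fix definitions. Section \ref{sec:submatrix} maps the graph to a Gaussian matrix. Section \ref{sec:reduction} states the reduction and its guarantees, Section \ref{sec:multiply} proves the key lemma, and Section \ref{sec:proof} assembles the proof.

\subsection{Overview of Techniques}

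\paragraph{Multiplying and adding back.} Suppose that we hold $Y=\lambda vv^\top+W$, where $W$ is a square matrix of independent standard Gaussians. Draw a Gaussian matrix $Z$ with $n$ columns and consider
$$Z+bYZ=(I+b\lambda vv^\top)Z+bWZ,\qquad b\asymp n^{-1/2}.$$
Given $Z$, the rows of the unwanted term $bWZ$ are independent Gaussian vectors with covariance $b^2Z^\top Z$. We know this covariance, because we drew $Z$ ourselves. Adding independent rows with covariance $I-b^2Z^\top Z$ turns the unwanted term into white noise that is independent of $Z$. The columns of the result are then i.i.d.\ Gaussian with covariance
$$(I+b\lambda vv^\top)^2+I=2I+(2b\lambda+b^2\lambda^2)vv^\top.$$
A planted subgraph supplies $\lambda\approx k$. The quadratic term $b^2\lambda^2\approx k^2/n$ is the signal obtained by the random rotations of \cite{BBH18}. The linear term $2b\lambda\approx k/\sqrt n$ is the tight signal, and it appears only because $Z$ is added back.

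\paragraph{Preparing the matrix.} To obtain $Y$ from a graph, we first supply the missing diagonal by putting a loop on every vertex and hiding these loops among new vertices. We then turn each edge into two Gaussian entries, and each loop into one, by choosing the sign of a Gaussian vector.

\subsection{Related Work on Reduction Techniques}

Several of the ideas above are borrowed. Hiding a planted diagonal inside a larger matrix is due to Brennan, Bresler and Huleihel \cite{BBH19}. Gaussianization of edges goes back to Ma and Wu \cite{MW15} and was developed into rejection kernels in \cite{BBH18,BBH19}; our sign kernel is a way to sample essentially the same conditional laws without a rejection loop. We include short proofs of both steps. Restoring white noise after a linear map by adding the complementary covariance is used in the dense Bernoulli rotations of \cite{BB20}. The part that we believe is new is Lemma \ref{lem:multiply}, where the linear map is a Gaussian matrix that is also added to the output.

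\subsection{Notation}

We write $\mL(X)$ for the law of $X$, $\TV$ for total variation distance, and $\|\cdot\|$ for the Euclidean and operator norms. A \emph{standard Gaussian matrix} has i.i.d.\ $\mN(0,1)$ entries. For a set $T$ of size $k$, let $\mathbf 1_T$ be its indicator vector and let $v_T=\mathbf 1_T/\sqrt k$. If $\mA$ is a randomized map, $\mA(P)$ is the law of its output on an input with law $P$. Logarithms are natural.

\section{Problem Formulations}
\label{sec:problems}

\begin{definition}[Planted Dense Subgraph]
In $\pr{pds}(N,k,p,q)$ we observe a graph on $[N]$. Under $H_0$ it has the Erd\H{o}s--R\'enyi law $\mG(N,q)$. Under $H_1$ it has the law $\mG(N,k,p,q)$: a $k$-set $S$ is drawn uniformly, and edges appear independently, with probability $p$ inside $S$ and probability $q$ elsewhere.
\end{definition}

\begin{definition}[Uniform Biased Sparse PCA]
In $\pr{ubspca}(n,k,d,\theta)$ we observe $n$ vectors in $\bR^d$. Under $H_0$ their law is $\mN(0,I_d)^{\otimes n}$. Under $H_1$ a $k$-set $T\subseteq[d]$ is drawn uniformly, and their law given $T$ is $\mN(0,I_d+\theta v_Tv_T^\top)^{\otimes n}$.
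\end{definition}

The \emph{error} of a test is the sum of its Type I and Type II error probabilities. A sequence of problems is \emph{hard} if the error of every randomized polynomial-time test has limit inferior at least $1$. Hardness of \pr{ubspca} implies hardness of the composite formulations in \cite{BB19}, since a test does at least as well on a random alternative as on the worst one.

\section{Background on Average-Case Reductions}
\label{sec:background}

We work in the computational model of \cite{BB19}, in which explicit real expressions are evaluated exactly and Gaussian and Bernoulli variables can be sampled at unit cost.

We use without comment that $\TV$ satisfies the triangle inequality, is subadditive over product measures, is jointly convex, and does not increase under randomized maps. In particular, the total variation errors of consecutive steps of a reduction add. If a reduction maps each hypothesis of one problem to within $\eta$ of the corresponding hypothesis of another, then a test for the second problem gives a test for the first whose error is larger by at most $2\eta$. We also need one standard estimate.

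\begin{fact}[{\cite[Theorem II.13]{DS01}}]
\label{fact:norm}
If $Z$ is an $m\times n$ standard Gaussian matrix and $t>0$, then $\bP[\|Z\|\ge\sqrt m+\sqrt n+t]\le e^{-t^2/2}$.
\end{fact}

\section{Mapping to a Gaussian Submatrix Problem}
\label{sec:submatrix}

From now on, $\epsilon\in(0,1]$, $0\le q<p\le1$, $N\ge2$ and $1\le k\le N/2$. We set
$$m=\lceil(1+\epsilon)N\rceil\le2N,\qquad r=1-\epsilon/3,\qquad\delta=\min\{p-q,\,1-r\}.$$
Constants hidden by $O(\cdot)$ in total variation bounds depend only on $\epsilon$.

\subsection{Planting Loops}

For $T\subseteq[m]$, let $\mQ_T$ be the law of the following graph on $[m]$, with independent edges and loops. An edge $\{i,j\}$ with $i\ne j$ has probability $p$ if $i,j\in T$ and probability $q$ otherwise. A loop at $i$ has probability $1$ if $i\in T$ and probability $r$ otherwise. We write $\bE_T$ for the mixture over a uniform $k$-set $T\subseteq[m]$.

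\begin{algbox}
\textbf{Algorithm} \pr{Plant-Loops}

\smallskip
\textit{Input}: A graph $G$ on $[N]$
\begin{enumerate}
\item Add vertices $N+1,\dots,m$. Make each pair containing a new vertex an edge independently with probability $q$.
\item Draw $L\sim\Bin(m,r)$ and put loops at the vertices $1,\dots,L$.
\item Relabel the vertices by a uniformly random permutation and output the graph.
\end{enumerate}
\end{algbox}

\begin{lemma}[Planting Loops]
\label{lem:loops}
The map $\mA=\pr{Plant-Loops}$ satisfies
$$\mA(\mG(N,q))=\mQ_\emptyset\qquad\text{and}\qquad\TV\big(\mA(\mG(N,k,p,q)),\,\bE_T\mQ_T\big)=O(k/\sqrt N).$$
\end{lemma}

\begin{proof}
Let $U$ be the set of looped vertices and let $T$ be the relabeled planted set, with $T=\emptyset$ under $H_0$. Given $(T,U)$, the edges have the same law in the output and in the target. So it suffices to compare the laws of $(T,U)$. Under $H_0$, the set $U$ is uniform given its size, and its size is $\Bin(m,r)$. Hence it contains each vertex independently with probability $r$, as required.

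Now consider $H_1$. Given $L=\ell\ge N$, every planted vertex has a loop, so $(T,U)$ is uniform among pairs $T\subseteq U$ of sizes $k$ and $\ell$. By symmetry the same is true in the target given $|U|=\ell$. In the target, $|U|$ has the law of $B+k$, where $B\sim\Bin(m-k,r)$. The distance to be bounded is therefore at most
$$\bP[L<N]+\TV\big(\mL(L),\mL(B+k)\big).$$
Since $\bE L=rm\ge(1+\epsilon/3)N$, the first term is $O(1/N)$ by Chebyshev's inequality. For the second, note that the mass function $f$ of $B$ is unimodal, so
$$\TV\big(\mL(B),\mL(B+1)\big)=\tfrac12\sum_j|f(j)-f(j-1)|=\max_jf(j)=O(1/\sqrt N),$$
where the last step is Stirling's formula. We can write $L=B+B'$ with $B'\sim\Bin(k,r)$ independent of $B$. Given $B'$, the law of $B+k$ is obtained from that of $B+B'$ by at most $k$ unit shifts. The second term is thus $O(k/\sqrt N)$.
\end{proof}

\subsection{Gaussianization by Random Signs}

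A sample from $\mN(u,I)$ and a sample from $\mN(-u,I)$ have the same law up to a global sign. The next kernel draws such a sample and uses its input bit only to choose the sign.

\begin{algbox}
\textbf{Algorithm} \pr{Sign-Kernel}

\smallskip
\textit{Inputs}: A bit $B$, probabilities $P,Q$ with $P-Q\ge\delta$, and a vector $u\in\bR^\ell$
\begin{enumerate}
\item Set $\xi=(2B-P-Q)/(P-Q)$ and draw $R\sim\mN(u,I_\ell)$.
\item If $|\ip uR|\le\delta/2$, draw $\sigma\in\{-1,1\}$ with mean $\xi\tanh\ip uR$. Otherwise set $\sigma=1$.
\item Output $u+\sigma R$.
\end{enumerate}
\end{algbox}

Step 2 is well defined because $|\xi|\le2/\delta$ and $|\tanh x|\le|x|$.

\begin{lemma}[Sign Kernel]
\label{lem:sign}
If $\|u\|^2\le\delta^2/(96\log m)$, then \pr{Sign-Kernel} maps $\Bern(Q)$ to $\mN(0,I_\ell)$ and $\Bern(P)$ to $\mN(2u,I_\ell)$, each within total variation $2m^{-3}$.
\end{lemma}

\begin{proof}
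Let $s=\bE\xi$, which equals $-1$ for $B\sim\Bern(Q)$ and $1$ for $B\sim\Bern(P)$. Let $\sigma^*$ be a sign with $\bE[\sigma^*\mid R]=s\tanh\ip uR$, and let $\varphi$ be the density of $\mN(0,I_\ell)$. Summing over the two possibilities $R=\pm x$, the density of $\sigma^*R$ at $x$ is
$$\big(\varphi(x-u)+\varphi(x+u)\big)\cdot\frac{1+s\tanh\ip ux}{2}=\varphi(x-su),$$
because $\varphi(x\mp u)=\varphi(x)e^{-\|u\|^2/2}e^{\pm\ip ux}$. So $u+\sigma^*R\sim\mN((1+s)u,I_\ell)$ has exactly the target law.

The signs $\sigma$ and $\sigma^*$ have the same law given $R$ whenever $|\ip uR|\le\delta/2$. Since $\ip uR\sim\mN(\|u\|^2,\|u\|^2)$ and $\|u\|^2\le\delta/4$, this condition fails with probability at most $2\exp(-\delta^2/(32\|u\|^2))\le2m^{-3}$.
\end{proof}

Given a graph with loops on $[m]$ and a number $\mu$, the map \pr{Gaussianize} builds $Y\in\bR^{m\times m}$ by independent runs of \pr{Sign-Kernel}:
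\begin{itemize}
\item for $i<j$, the pair $(Y_{ij},Y_{ji})$ is the output on the indicator of the edge $\{i,j\}$, with $(P,Q)=(p,q)$ and $u=(\mu/2,\mu/2)$;
\item the entry $Y_{ii}$ is the output on the indicator of the loop at $i$, with $(P,Q)=(1,r)$ and $u=\mu/2$.
\end{itemize}

\begin{lemma}[Gaussianization]
\label{lem:gauss}
Let $|\mu|\le\delta/(7\sqrt{\log m})$ and let $W$ be an $m\times m$ standard Gaussian matrix. For every $T\subseteq[m]$,
$$\TV\big(\pr{Gaussianize}(\mQ_T),\,\mL(\mu\mathbf 1_T\mathbf 1_T^\top+W)\big)\le2/m.$$
\end{lemma}

\begin{proof}
There are at most $m^2$ runs, their inputs are independent, and each has $\|u\|^2\le\mu^2/2\le\delta^2/(98\log m)$. Add the errors from Lemma \ref{lem:sign}.
\end{proof}

\section{Gaussian Multiplication and Strong Lower Bounds for Sparse PCA}
\label{sec:reduction}

We can now give the whole reduction. Its parameters are chosen so that $(1+b\lambda)^2=1+2\theta$.

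\begin{algbox}
\textbf{Algorithm} \pr{Graph-to-Samples}

\smallskip
\textit{Inputs}: A graph $G$ on $[N]$ and target parameters $(n,k,d,\theta)$. Set
$$b=\frac1{4\sqrt n},\qquad\lambda=\frac{\sqrt{1+2\theta}-1}{b},\qquad\mu=\frac\lambda k.$$
\begin{enumerate}
\item \textit{Plant Loops}: Apply \pr{Plant-Loops} to $G$.
\item \textit{Gaussianize}: Apply \pr{Gaussianize} with parameter $\mu$ to obtain $Y\in\bR^{m\times m}$.
\item \textit{Multiply}: Draw independent $m\times n$ standard Gaussian matrices $Z$ and $H$. If $I_n-b^2Z^\top Z$ is positive definite, compute its Cholesky factorization $C^\top C$ and set
$$X=\frac1{\sqrt2}\left(Z+bYZ+HC\right).$$
Otherwise set $X=0$.
\item \textit{Pad}: Append $d-m$ rows of independent $\mN(0,1)$ entries to $X$, permute the $d$ rows uniformly at random, and output the $n$ columns.
\end{enumerate}
\end{algbox}

\begin{theorem}[Gaussian Multiplication Reduction]
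\label{thm:main}
Let $\epsilon\in(0,1]$, $0\le q<p\le1$ and $\delta=\min\{p-q,\epsilon/3\}$. Suppose that $1\le k\le N/2$ and
$$n\ge N,\qquad d\ge(1+\epsilon)N,\qquad0<\theta\le\frac\delta{40}\sqrt{\frac{k^2}{n\log N}}.$$
Then $\mA=\pr{Graph-to-Samples}$ runs in $\mathrm{poly}(n,d)$ time, and under both $H_0$ and $H_1$,
$$\TV\big(\mA(\pr{pds}(N,k,p,q)),\,\pr{ubspca}(n,k,d,\theta)\big)=O(k/\sqrt N),$$
where the implied constant depends only on $\epsilon$.
\end{theorem}

Theorem 5.1 of \cite{BB19} asserts that this distance tends to zero for $\theta\le c\sqrt{k^2/(n\log N)}$ and a small constant $c$. It assumes that $N=\omega(k^2)$, that $n=\omega(N^3)$, that $n,d\le\mathrm{poly}(N)$, and that $d\ge(p/Q'+\epsilon)N+k$ for a certain constant $Q'<p$. Since $p/Q'>1$, it is a special case of Theorem \ref{thm:main}.

\begin{corollary}[Strong Lower Bounds for Sparse PCA]
\label{cor:main}
Fix $0<q<p\le1$ and let $c=\min\{p-q,1/3\}/40$. Consider a sequence of parameters $(n,k,d,\theta)$ in which $n,d\to\infty$ are polynomially related and $0<\theta\le c\sqrt{k^2/(n\log n)}$. Then $\pr{ubspca}(n,k,d,\theta)$ is hard in each of the following cases.
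\begin{enumerate}
\item For some $\alpha\in(0,1/2]$, we have $k=o(\min\{n,d\}^\alpha)$, and $\pr{pds}(N,K,p,q)$ is hard for all sequences with $K=o(N^\alpha)$.
\item For some $\alpha\in(0,1/2)$, we have $k=O(\min\{n,d\}^\alpha)$, and $\pr{pds}(N,K,p,q)$ is hard for all sequences with $K=O(N^\alpha)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} with $\epsilon=1$ and $N=\lfloor\min\{n,d\}/2\rfloor$. In both cases $\pr{pds}(N,k,p,q)$ is hard and $k=o(\sqrt N)$. The reduction runs in $\mathrm{poly}(N)$ time and changes the error of any test by $o(1)$.
\end{proof}

The second case contains Corollary 5.1 of \cite{BB19}, which treats $k=O(n^{\alpha/3})$ and $k=O(d^\alpha)$. The polynomial relation between $n$ and $d$ is implicit there, through the hypothesis $n,d\le\mathrm{poly}(N)$ of the theorem from which it is deduced.

\section{From a Spiked Matrix to Spiked Samples}
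\label{sec:multiply}

This section analyzes Step 3, which takes the place of all the Wishart analysis in \cite{BB19}. Sparsity plays no role in it.

\begin{lemma}[Gaussian Multiplication]
\label{lem:multiply}
Let $m\le2n$ and $b=1/(4\sqrt n)$. Let $Y=\lambda vv^\top+W$, where $\lambda\in\bR$, $v\in\bR^m$ is a unit vector, and $W$ is an $m\times m$ standard Gaussian matrix. Then the columns of the matrix $X$ formed in Step 3 satisfy
$$\TV\big(\mL(X),\,\mN(0,I_m+\theta vv^\top)^{\otimes n}\big)\le e^{-n/2},\qquad\text{where}\quad\theta=\frac{(1+b\lambda)^2-1}2.$$
\end{lemma}

\begin{proof}
Let $E$ be the event that $I_n-b^2Z^\top Z$ is positive definite, which is the event $\|Z\|<4\sqrt n$. Fact \ref{fact:norm} with $t=\sqrt n$ gives $\bP[E^c]\le e^{-n/2}$. Define
$$\Gamma=\begin{cases}bWZ+HC&\text{on }E,\\ H&\text{on }E^c.\end{cases}$$
Condition on $Z$. On $E$, the rows of $\Gamma$ are independent centered Gaussian vectors with covariance $b^2Z^\top Z+C^\top C=I_n$. On $E^c$ they have this law by definition. Thus $\Gamma$ is a standard Gaussian matrix that is independent of $Z$.

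On $E$, the matrix $X$ is equal to
$$X^*=\frac1{\sqrt2}\Big((I_m+b\lambda vv^\top)Z+\Gamma\Big).$$
Since $Z$ and $\Gamma$ are independent standard Gaussian matrices, the columns of $X^*$ are i.i.d.\ centered Gaussian vectors with covariance
$$\frac12\Big((I_m+b\lambda vv^\top)^2+I_m\Big)=I_m+\theta vv^\top.$$
So $X^*$ has exactly the target law, and $\bP[X\ne X^*]\le e^{-n/2}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}

Each step takes $\mathrm{poly}(n,d)$ time. The hypotheses give $m\le d$ and $m\le2n$. Using $\sqrt{1+2\theta}-1\le\theta$ and $\log m\le2\log N$, we also have
$$0<\mu\le\frac{4\theta\sqrt n}k\le\frac\delta{10\sqrt{\log N}}\le\frac\delta{7\sqrt{\log m}}.$$
Hence Lemmas \ref{lem:loops}, \ref{lem:gauss} and \ref{lem:multiply} all apply.

Suppose that $H_1$ holds. Note that $\mu\mathbf 1_T\mathbf 1_T^\top=\lambda v_Tv_T^\top$ when $|T|=k$. Applying Lemmas \ref{lem:gauss} and \ref{lem:multiply} for each fixed $T$ and then averaging, we find that Steps 1--3 pass through the laws
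$$\mG(N,k,p,q)\ \longrightarrow\ \bE_T\,\mQ_T\ \longrightarrow\ \bE_T\,\mL(\lambda v_Tv_T^\top+W)\ \longrightarrow\ \bE_T\,\mN(0,I_m+\theta v_Tv_T^\top)^{\otimes n}$$
with errors $O(k/\sqrt N)$, $2/m$ and $e^{-n/2}$. Step 4 adds independent noise coordinates and moves $T$ to a uniform $k$-subset of $[d]$. It therefore maps the last law exactly to the alternative of $\pr{ubspca}(n,k,d,\theta)$.

Suppose that $H_0$ holds. We use Lemma \ref{lem:gauss} with $T=\emptyset$ and Lemma \ref{lem:multiply} with zero spike. Steps 1--4 then pass through the laws
$$\mG(N,q)\ \longrightarrow\ \mQ_\emptyset\ \longrightarrow\ \mL(W)\ \longrightarrow\ \mN(0,I_m)^{\otimes n}\ \longrightarrow\ \mN(0,I_d)^{\otimes n}$$
with errors $0$, $2/m$, $e^{-n/2}$ and $0$. In both cases the errors sum to $O(k/\sqrt N)$. \qed

\section{Discussion, Extensions and Open Problems}

\paragraph{Reducing from the Spiked Wigner Model.} Let $Y_0=\lambda vv^\top+(A+A^\top)/\sqrt2$, where $A$ is a $d\times d$ standard Gaussian matrix and $v$ is any unit vector. Draw an independent copy $A'$ of $A$. A covariance check shows that $Y_0/\sqrt2+(A'-A'^\top)/2$ is $\lambda vv^\top/\sqrt2$ plus a standard Gaussian matrix. For every $n\ge d$, Lemma \ref{lem:multiply} then produces $n$ samples with the same spike $v$ and with
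$$\theta=\frac\lambda{4\sqrt{2n}}+\frac{\lambda^2}{64n},$$
up to total variation $e^{-n/2}$. For $0<\lambda=O(\sqrt d)$, this is the correspondence $\lambda\asymp\theta\sqrt n$ studied in \cite{BH25}, now realized in the Wigner-to-covariance direction throughout the range $n\ge d$.

\paragraph{Negative Spikes.} Lemmas \ref{lem:gauss} and \ref{lem:multiply} allow $\mu$ and $\lambda$ to be negative. For $-1/2<\theta<0$ we have $|\sqrt{1+2\theta}-1|\le2|\theta|$. So Theorem \ref{thm:main} also holds for these $\theta$, with the same proof, when $|\theta|\le(\delta/80)\sqrt{k^2/(n\log N)}$. Lower bounds for negative spikes were obtained in \cite{BB20} from variants of the \pr{pc} conjecture.

\subsection{Open Problems}

\begin{itemize}
\item \textbf{Logarithmic Factors.} Step 3 loses only a constant factor in the signal, while Gaussianization loses $\sqrt{\log N}$. Can this loss be avoided when reducing from a graph?
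\item \textbf{Non-Gaussian Noise.} Lemma \ref{lem:multiply} relies on the closure of Gaussian laws under linear maps. Is there an equally direct reduction to sparse PCA with other noise distributions? This would address the universality question raised in \cite{BB19}.
\end{itemize}

\end{document}
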